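# SHARP STRUCTURE THEOREMS FOR EMBEDDED DISKS WITH MEAN CURVATURE IN $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2<p\le\infty$. We consider disks properly embedded in the unit ball with $\|H\|_{L^p}\le\lambda<(4\pi)^{1/p}$. Wherever such a disk fails to be graphical on a small scale, it contains a flat multi-valued graph which starts on that scale and extends a definite fraction of the way to the boundary. Nothing is assumed about $\nabla H$, the second fundamental form or the area. Neither the range of $p$ nor the constant $(4\pi)^{1/p}$ can be improved. We also prove a one-sided estimate and a lamination theorem, and describe the singularities of limits of embedded disks with $\|H\|_{L^p}$ bounded.

## Introduction

Colding and Minicozzi [5] showed that an embedded minimal disk contains a small multi-valued graph near a point of large curvature, and that this graph extends to a definite scale. From this they derived their one-sided curvature estimate and their lamination theorem. Tinaglia found the small multi-valued graph in disks of constant mean curvature [22], and then in disks whose mean curvature $H=\frac{k_1+k_2}{2}$ is small in $L^p$ [23]. The latter theorem assumes a bound on $\|\nabla H\|_{L^q}$ with $q>2$, and that $|A|$ is almost maximal at the given point. It requires $H$ to be small in terms of the bound on $\nabla H$, and the graph it produces lives on the scale of the curvature. The problem of classifying the singularities of limits of embedded disks with $\|H\|_{L^p}$ bounded is posed in [23].

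Since then, Meeks and Tinaglia [16, 17, 18] have proved the extension theorem, the one-sided estimate and the lamination theorem when $H$ is constant, whatever its value. For variable $H$, Bourni and Tinaglia [2, 3] obtained curvature and $C^{1,\alpha}$ estimates under a bound on $\int|A|^2$, which excludes unbounded spiraling. Here we prove the three theorems for variable $H$.

The example in [23, Section 5] shows that the value of $|A|$ at a point says nothing about the shape of a surface if only the size of $H$ is controlled. We use the *flatness radius* instead. For $y\in\mathbb R^3$, let $r(y)$ be the supremum of those $t\le\operatorname{dist}(y,\partial\Sigma)$ such that any two tangent planes of $\Sigma\cap B_t(y)$ make an angle of at most $1/10$.

**Theorem 0.1.** *Given $2<p\le\infty$, $0\le\lambda<(4\pi)^{1/p}$, $N\in\mathbb Z_+$ and $\varepsilon>0$, there is a constant $C$ with the following property. Let $\Sigma\subset\overline B_R$ be a compact embedded disk with $\partial\Sigma\subset\partial B_R$ and*
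$$R^{1-2/p}\|H\|_{L^p(\Sigma)}\le\lambda .$$
*Let $x\in\Sigma$, put $d=R-|x|$, and suppose that $r(x)\le r_0<d/C^2$. Then, after a rigid motion taking $x$ to the origin:*

1. *$\Sigma$ contains an $N$-valued graph $\Sigma_g$ over $D_{d/C}\setminus D_{Cr_0}$ with gradient at most $\varepsilon$, and $\operatorname{dist}_\Sigma(0,\Sigma_g)\le 2Cr_0$.*
2. *At every $y\in\Sigma$ with $Cr_0\le|y|\le d/C$ and $y_1^2+y_2^2\ge\varepsilon^2|y|^2$, the normal line makes an angle of at most $\varepsilon$ with the vertical.*

The statement is false for $p\le2$ and any $\lambda>0$. It is also false for $\lambda>(4\pi)^{1/p}$. We do not decide the endpoint $\lambda=(4\pi)^{1/p}$. The main theorem of [23] is recovered in Remark 5.2. The lamination theorem is Theorem 3.1 and the one-sided estimate is Corollary 5.3. Corollary 5.4 treats the problem posed in [23], for $2<p<\infty$ and an arbitrary bound on $\|H\|_{L^p}$.

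Several tools of [5, 16] are missing here. There is no mean convex side in which to construct stable barriers, and convergence with high multiplicity does not force stability. We argue instead at the first scale where the double spiral staircase picture fails. Below that scale the picture holds, and we show that this, together with the uniqueness of the helicoid [15], already determines the blow-up limit. The choice of scale is in the spirit of [6], and the outline of the analysis of the limit follows [5, 12, 18].

## 1. Minimal Surfaces and Limits

**1. Definitions.** Surfaces called $\Sigma$ or $\Sigma_n$ are smooth, compact and embedded. Balls $B_t$ and planar disks $D_t$ are centered at the origin unless a center is given. Until Section 6 we fix $2<p\le\infty$ and put
$$\beta=1-2/p,\qquad q=\min(p,4),\qquad \alpha=1-2/q.$$
Constants may depend on $p$.

We write $(\rho,\theta)$ for polar coordinates in the horizontal plane. An *$N$-valued graph over $D_b\setminus D_a$* is the graph of a function $u$ on $\{a\le\rho\le b,\ |\theta|\le N\pi\}$ whose *separation* $w=u(\rho,\theta+2\pi)-u(\rho,\theta)$ never vanishes. The *tilt* of a plane with respect to a unit vector $e$ is the angle between its normal line and $\mathbb Re$. If $e$ is not mentioned, it is $e_3$.

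If a graph over $D_t$ has $|\nabla u|\le1$ and $t^\beta\|H\|_{L^p}\le1$, then
$$t^\alpha\|\nabla^2u\|_{L^q(D_{t/2})}+t^\alpha[\nabla u]_{\alpha,D_{t/2}}\le C\big(\operatorname{osc}_{D_t}\nabla u+t^\beta\|H\|_{L^p}\big).\tag{1.1}$$
Indeed, the De Giorgi–Nash estimate for the differentiated equation makes the coefficients Hölder continuous. One then applies the $W^{2,q}$ estimate to $u$ minus an affine function; see [9].

The function $r$ is 1-Lipschitz, and $r\ge\min\{c(\Sigma),\operatorname{dist}(\cdot,\partial\Sigma)\}$ for some $c(\Sigma)>0$. Each point of $\Sigma\cap B_{r(y)/2}(y)$ is the center of a graph in $\Sigma$ over a disk of radius $r(y)/3$, with gradient less than 1.

**Definition 1.1.** $\Sigma$ is *admissible in $B_R(y)$* if

- $\partial\Sigma\cap B_R(y)=\emptyset$ and $R^\beta\|H\|_{L^p(\Sigma)}\le1$, and
- every piecewise smooth simple closed curve in $\Sigma\cap B_R(y)$ of length $\ell\le R$ bounds a disk in $\Sigma$ of area at most $\ell^2$.

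A sequence is *admissible* if $\Sigma_n$ is admissible in $B_{R_n}$ with $R_n\to\infty$.

Admissibility is scale invariant and passes to smaller balls. We verify it for the disks of Theorem 0.1 in Section 4.

**2. Results on minimal surfaces.** We use the following theorems. A *limit leaf* of a lamination is a leaf which is not transversally isolated.

- **(M1)** A complete, embedded, simply connected minimal surface in $\mathbb R^3$ is proper [6], and hence a plane or a helicoid [15].
- **(M2)** There is $c>0$ with the following property. If an embedded minimal disk in $\{x_3>0\}$ contains the intrinsic ball $\mathcal B_{2t}(x)$ in its interior, and $|x|<ct$, then $|A|\le1/t$ on $\mathcal B_t(x)$ [6, Corollary 0.8].
- **(M3)** Every two-sided cover of a limit leaf of a minimal lamination is stable [13]. A two-sided stable minimal surface in $\mathbb R^3$ has $|A|(x)\le C/t$ whenever $\mathcal B_t(x)$ is relatively compact [20]. If complete, it is a plane [8].
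- **(M4)** Two disjoint, connected, properly embedded minimal surfaces in $\mathbb R^3$ are planes [10].

**3. Limits of admissible sequences.** Let $\Sigma_n$ be admissible, with flatness radii $r_n$. After passing to a subsequence, $r_n$ converges locally uniformly to a function $r_\infty$, possibly identically $\infty$, and the $\Sigma_n$ converge as closed sets. We call $S=\{r_\infty=0\}$ the *singular set*.

Off $S$, the local graphs subconverge in $C^1$ by (1.1). Their limits are minimal because $\|H_n\|_{L^p}\to0$, and by the maximum principle they are locally disjoint or equal. Thus the limit set is a minimal lamination $\mathcal L$ of $\mathbb R^3\setminus S$, and tangent planes converge there. We write $\Sigma_n\to(\mathcal L,S)$. We call $\mathcal L$ *flat* if its leaves, if any, lie in parallel planes. Three facts will be used repeatedly.

**(L1)** Suppose that $x_n\in\Sigma_n$ converge to a point $x$ of a leaf. Any compact path or disk immersed in that leaf through $x$ lifts, for large $n$, to $\Sigma_n$ through $x_n$. The lifts converge to it in $C^1$.

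**(L2)** Let $\Omega$ be a compact connected two-sided domain in a leaf which is not a limit leaf. For large $n$, the part of $\Sigma_n$ in a thin normal neighborhood of $\Omega$ is a nonempty union of graphs over $\Omega$. Indeed, it is a finite covering whose sheets are ordered by height.

**(L3)** If $\mathcal L$ is flat, then $r_\infty=\operatorname{dist}(\cdot,S)$. Suppose instead that $S=\emptyset$ and $\mathcal L$ is a helicoid of pitch $s$, that is, congruent to $x_3=\pm s\theta$. Then $r_\infty\le s$ on the axis, and
$$r_\infty\ge c_0\big(s+\operatorname{dist}(\cdot,\text{axis})\big)$$
everywhere, for an absolute constant $c_0\in(0,1)$. This follows from the screw symmetry and from the fact that the tilt of $x_3=\pm s\theta$ is $\arctan(s/\rho)$.

## 2. Extending Multi-valued Graphs

In this section we show that a multi-valued graph which is flat on each scale cannot turn slowly from one scale to another. For minimal graphs, the use of the Harnack inequality for the separation and of the Cauchy formula for the gradient goes back to [4, 5].

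**Lemma 2.1.** *There are $\eta\in(0,1/100)$ and $C$ such that the following holds. Let $u_1>u_2$ be functions on*
$$\{\log^2(\rho/\rho_0)+(\theta-\theta_0)^2\le36\}$$
*with $|\nabla u_i|\le\eta$, whose graphs satisfy $\rho_0^\beta\|H\|_{L^p}\le h\le\eta$. Then $w=u_1-u_2$ satisfies*
$$|\nabla w|\le\frac{w}{2\rho_0}+Ch\quad\text{at }(\rho_0,\theta_0).$$

*Proof.* Scale so that $\rho_0=1$ and use the conformal coordinate $\log\rho+i\theta$. On the concentric disk of radius 5 we have $\operatorname{div}(a\nabla w)=f$. Here $\|f\|_{L^q}\le Ch$, and $\|a-I\|_{C^\alpha}\le C\eta$ by (1.1).

Write $w=w_0+w_1$, where $w_1$ solves the same equation with zero boundary values. Then $\|w_1\|_{C^1}\le Ch$, and $w_0$ is a positive solution of the homogeneous equation. A positive harmonic function on this disk has logarithmic gradient at most $2/5$ at the center. By the Harnack inequality, Schauder estimates and compactness, $|\nabla w_0|\le w_0/2$ at the center if $\eta$ is small. □

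From now on $M=2^{14}$.

**Lemma 2.2.** *After decreasing $\eta$, the following holds. Let $u$ be a 10-valued graph over $D_b\setminus D_a$, where $b\ge Ma$, with $|\nabla u|\le\eta$ and $\delta:=b^\beta\|H\|_{L^p}\le\eta$. Put*
$$\omega_a=\sup_{\rho\le Ma}|\nabla u|,\qquad \omega_b=\operatorname*{osc}_{\rho\ge b/M}\nabla u,\qquad \mu(\rho)=\omega_a(a/\rho)^{1/2}+\delta(\rho/b)^\beta .$$
*Then*
$$|w|/\rho+|\nabla w|\le C\mu(\rho)\quad\text{for }2^9a\le\rho\le2^{-9}b,\ |\theta|\le6\pi,\tag{2.1}$$
$$|\nabla u|\le C(\omega_a+\omega_b+\delta)\quad\text{on }\{\rho=b\}.\tag{2.2}$$

*Proof.* We may assume $w>0$. On the region in (2.1), Lemma 2.1 gives
$$\rho\,\partial_\rho(w/\rho)\le-\tfrac12\,w/\rho+C\delta(\rho/b)^\beta .$$
At $\rho=2^9a$ we have $w/\rho\le2\pi\omega_a$. Integrating, and using Lemma 2.1 again, we obtain (2.1).

If $b\le M^2a$, then (2.2) is trivial, so assume $b>M^2a$. Let $g=u_{x_1}-iu_{x_2}$. The mean curvature equation gives
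$$|\bar\partial g|=\tfrac12|\Delta u|\le C\eta^2|\nabla^2u|+C|H|.$$
Choose $\chi\in C_c^\infty(-2\pi,2\pi)$ with $\chi\ge0$ and $\sum_k\chi(\theta+2\pi k)=1$. Define the single-valued function
$$G_0=\sum_k\chi(\theta+2\pi k)\,g(\rho,\theta+2\pi k).$$
On consecutive sheets $g$ differs by $|\nabla w|$ in modulus. So for $2^9a\le\rho\le2^{-9}b$ we have $|g-G_0|\le C\mu$ when $|\theta|\le3\pi$. For the same reason, the terms of $\bar\partial G_0$ containing $\chi'$ add up to at most $C\mu/\rho$.

Using radial cutoffs, modify $G_0$ to a function $G$ on $\mathbb C$ which equals $0$ for $\rho\le2^{10}a$, equals $G_0$ for $2^{11}a\le\rho\le2^{-11}b$, and equals the constant $g(b,0)$ for $\rho\ge2^{-10}b$. Set
$$Q_j=\{2^j\le\rho\le2^{j+1}\},\qquad E_j=\operatorname{osc}_{Q_j}G,\qquad F_j=2^{j\alpha}\|\bar\partial G\|_{L^q(Q_j)} .$$
If $Q_j$ and its two neighbors lie in $\{2^{11}a\le\rho\le2^{-11}b\}$, then (1.1) gives
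$$F_j\le C\eta^2(E_{j-1}+E_j+E_{j+1})+C\mu(2^j).$$
There are boundedly many other $j$ with $F_j\ne0$. For these, the three annuli lie in $\{\rho\le Ma\}$ or in $\{\rho\ge b/M\}$, so $F_j\le C(\omega_a+\omega_b+\delta)$.

The function $G-g(b,0)$ is the Cauchy transform of $\bar\partial G$. Since $q>2$, the transform of $1_{Q_j}\bar\partial G$ is bounded by $CF_j$. It is holomorphic off $Q_j$ and vanishes at infinity, so by the Schwarz lemma its oscillation on $Q_k$ is at most $C2^{-|j-k|}F_j$. Therefore
$$\sum E_k\le C\sum F_j\le C\eta^2\sum E_k+C(\omega_a+\omega_b+\delta).$$
For small $\eta$ the first term on the right is absorbed. Since $|g(b,0)|\le\sum E_k$, this proves (2.2). □

**Definition 2.3.** A pair $(y,t)\in\mathbb R^3\times(0,\infty)$ is *$\varepsilon$-good* for $\Sigma$, with direction $e$, if $\Sigma$ has tilt at most $\varepsilon$ with respect to $e$ at every point of $\Sigma\cap B_t(y)$ whose distance from $y+\mathbb Re$ is at least $\varepsilon t$.

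**Lemma 2.4.** *There are $\varepsilon_0>0$ and $C_1\ge1$ such that the following holds for $\varepsilon\le\varepsilon_0$, $N\ge10$ and $4Ma\le T$. Suppose that*

- *$\partial\Sigma\cap B_T=\emptyset$ and $T^\beta\|H\|_{L^p}\le\varepsilon$;*
- *$(0,t)$ is $\varepsilon$-good for all $t\in[a,T]$;*
- *$\Sigma$ contains an $N$-valued graph $u$ over $D_{Ma}\setminus D_a$ with $|u|\le\varepsilon\rho$ and $|\nabla u|\le\varepsilon$.*

*Then this graph extends in $\Sigma$ over $D_{T/4}\setminus D_a$ with gradient at most $C_1\varepsilon$. Moreover, $\Sigma$ has tilt at most $C_1\varepsilon$ at all points with $2a\le|x|\le T/2$ and $\rho\ge C_1\varepsilon|x|$.*

*Proof.* Suppose that $u$ has been extended up to radius $b\in[Ma,T/4]$ with $|\nabla u|\le\eta$. Then $|u|\le\eta\rho$. For $t\in[a,b]$, let $e$ be a direction for the pair $(0,4t)$. The graph over $\{\rho=t\}$ is not contained in the tube of radius $4\varepsilon t$ about $\mathbb Re$. Hence $\mathbb Re$ makes an angle of at most $\eta+\varepsilon$ with the vertical. It follows that the whole part of the graph with $t/2\le\rho\le2t$ lies outside the tube, so $\nabla u$ oscillates there by at most $C\varepsilon$.

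In particular $\omega_b\le C\varepsilon$. By (2.2), $|\nabla u|\le C\varepsilon<\eta$ on $\{\rho=b,\ |\theta|\le N\pi\}$. Since $\Sigma$ is smooth and has no boundary in $B_T$, a continuity argument extends $u$ to radius $T/4$ with this bound. The separation stays nonzero by uniqueness of lifts of radial segments.

We now know that the directions of the pairs $(0,t)$, $4a\le t\le T$, are within $C\varepsilon$ of the vertical. Taking $t=2|x|$ gives the last assertion. □

## 3. Compactness Theorems

In this section we prove the lamination theorem.

**Theorem 3.1.** *If an admissible sequence converges to $(\mathcal L,S)$, then one of the following holds.*

1. *$S=\emptyset$ and $\mathcal L$ is a possibly empty union of parallel planes.*
2. *$S=\emptyset$ and $\mathcal L$ is a helicoid.*
3. *$S$ is a line, and $\mathcal L$ is the foliation of $\mathbb R^3\setminus S$ by the punctured planes orthogonal to $S$.*

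*In case (3), suppose that $S$ is the $x_3$-axis and that $x_n\in\Sigma_n$ converge to $0$. Then for each $N$, along a subsequence, $\Sigma_n$ contains $N$-valued graphs over $D_M\setminus D_1$ which tend to zero in $C^1$ and are at intrinsic distance at most 2 from $x_n$.*

We begin with the non-flat leaves. For constant mean curvature, the situation of Step 2 below is excluded in [18] by the structure theory of [14]. We give a direct argument.

**Proposition 3.2.** *Let an admissible sequence converge to $(\mathcal L,S)$. Suppose that the limit leaves are the sets $P\setminus S$, where $P$ ranges over a possibly empty family of horizontal planes. Suppose also that these planes cover $S$, and that each contains at most one point of $S$. Then either $\mathcal L$ is flat, or $S=\emptyset$ and $\mathcal L$ is a helicoid.*

*Proof.* The union of the planes is closed, and every other leaf is properly embedded, hence two-sided, in a component of its complement. If $\mathcal L$ is not flat, some leaf $L$ is not flat. Let $W$ be the component containing it. The set $S'=S\cap\partial W$ has at most two points, and every divergent path of finite length in $L$ converges to one of them.

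*Step 1: $L$ is simply connected.* Let $\gamma\subset L$ be a smooth simple closed curve. By (L2) and a diagonal argument, domains exhausting $L$ lift to $\Sigma_n$. The lifts of $\gamma$ bound disks $\Delta_n$ of bounded area, and we may assume that these all lie on the same side. Let $L^+$ be the component of $L\setminus\gamma$ on that side. Each compact subset of $L^+$ lifts into $\Delta_n$ for large $n$. Thus $\gamma$ separates $L$, and $L^+$ has finite area.

Relatively compact intrinsic balls of radius $t$ in $L$ have area at least $\pi t^2$. Hence every divergent sequence in $L^+\cup\gamma$ approaches $S'$. Since $\log|x-z|$ is subharmonic on minimal surfaces, for $\delta>0$ the functions
$$\pm x_3-\delta\sum_{z\in S'}\log|x-z|$$
attain their minima over $L^+\cup\gamma$ on $\gamma$. Letting $\delta\to0$, we see that $L^+$ stays away from $\partial W$. So $L^+\cup\gamma$ is compact. Its lift is then all of $\Delta_n$, and it is a disk. This proves Step 1.

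If $L$ is complete, it is a helicoid by (M1). Then $W=\mathbb R^3$, $S=\emptyset$, and $\mathcal L=L$ by (M4). It remains to prove completeness.

*Step 2: $L$ is complete.* Suppose not. After a translation and a reflection, $L\subset\{x_3>0\}$, and a path $\gamma\subset L$ of finite length converges to $0$, the only singular point of $P=\{x_3=0\}\subset\partial W$.

Let $d(x)$ be the infimum of the lengths of divergent paths in $L$ starting at $x$. We claim that $d(x)\to0$ as $x\to0$. Otherwise (M2) gives intrinsic balls of fixed radius and bounded curvature whose centers tend to $0$. By the maximum principle they subconverge to a disk in $P$. So $L$ contains graphs over a fixed disk $D_t$ at arbitrarily small positive heights. The path $\gamma$ would have to cross them, which contradicts embeddedness.

Let $Z=L\cap\{\rho=1,\ x_3\le h\}$, with $h>0$ small and generic. For $\xi\in Z$ of small height, lift the inward radial segment of $P$ to $L$, starting at $\xi$, until it is close to $0$. Then append a short divergent path. We obtain divergent paths $\gamma_\xi$ which lie in $\{\rho<1\}$ after their initial points and satisfy
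$$\int_{\gamma_\xi}|\nabla_Lx_3|\longrightarrow0\quad\text{as }x_3(\xi)\to0.\tag{3.1}$$
For small $h$, the set $Z$ contains no closed curve. Such a curve would bound a compact disk in $L\cap\{\rho\le1\}$, from which $\gamma_\xi$ could not escape. The curves of $Z$ are locally graphs over the unit circle, so they spiral monotonically from one turn to the next. Since $L$ is proper in $W$, it follows that $Z$ is a finite union of compact arcs and half-infinite arcs spiraling down to $P$.

As $x_3$ is positive, harmonic and nonconstant, $L$ is conformally the unit disk $\mathbb D$. Let $x_3^*$ be a harmonic conjugate. By (3.1), the oscillation on $\gamma_\xi$ of the bounded holomorphic function $(1+x_3+ix_3^*)^{-1}$ tends to zero. Koebe's lemma [19, Chapter 9] says that a nonconstant bounded holomorphic function cannot tend to a constant on arcs which approach $\partial\mathbb D$ and have diameters bounded below. Hence the Euclidean diameter of $\gamma_\xi$ in $\mathbb D$ tends to zero.

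Consequently each half-infinite arc of $Z$ converges to a single point of $\partial\mathbb D$. If not, a sequence of its subarcs, approaching $\partial\mathbb D$, would cross a fixed sector from side to side. Take $\xi$ on the middle ray of the sector and on one of these subarcs, far along the sequence. Then $\gamma_\xi$ stays in the sector, so it meets a later subarc. This is impossible because $\rho<1$ on $\gamma_\xi\setminus\{\xi\}$.

Let $\zeta_1,\dots,\zeta_k$ be the endpoints, and put
$$\psi(\zeta)=\sum_i\log\frac{2}{|\zeta-\zeta_i|}\ge0.$$
This harmonic function tends to $\infty$ along divergent sequences in $Z$. By the Harnack inequality along lifts of paths in $P\setminus\{0\}$, it tends to $\infty$ along every sequence in $L$ converging to a point of $P\setminus\{0\}$.

Let $U=L\cap\{x_3\le h\}$ and $f=x_3+\delta\psi$, where $\delta>0$. On $U\cap\{\rho\le1\}$ put $\Phi=-\log|x|$. On $U\cap\{\rho\ge1\}$ put $\Phi=\log\rho-x_3^2$. This second function, taken from [7], is superharmonic because $|\Delta_L\log\rho|\le|\nabla_Lx_3|^2/\rho^2$. Thus on each of the two sets, $\Phi$ is superharmonic and bounded below, and $f+\delta'\Phi$ is proper for every $\delta'>0$. Applying the minimum principle on each set and letting $\delta'\to0$ gives
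$$\inf_Uf=\inf_{Z\cup\partial U}f.$$
If this number is less than $h$, it is attained at a point of $Z$ interior to $U$, and $f$ is constant. That can happen for at most one $\delta$. So $f\ge h$ on $U$ for all other $\delta$, and therefore $x_3\ge h$ on $L$. This contradicts the existence of $\gamma$. □

We say that *a helicoid forms at $z$* if, along a subsequence, there are $y_n\to z$ and $s_n\to0$ such that $(\Sigma_n-y_n)/s_n$ converges, with empty singular set, to a helicoid. Moving $y_n$ by $O(s_n)$, we always arrange that its axis passes through the origin.

**Corollary 3.3.** *If the $\Sigma_n$ are admissible in a fixed ball about $z$ and $r_n(z)\to0$, then a helicoid forms at $z$.*

*Proof.* Let $\sigma_n=r_n(z)^{1/2}$. Let $y_n$ minimize $r_n(y)/(\sigma_n-|y-z|)$ on $B_{\sigma_n}(z)$, and put $s_n=r_n(y_n)$. The rescaled sequence is admissible. Its flatness radii equal 1 at the origin and are at least $1/2$ on balls exhausting $\mathbb R^3$. A subsequential limit thus has no singular points, and it is not flat by (L3). Its limit leaves are complete, hence planes by (M3). Proposition 3.2 applies. □

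Fix a small $\varepsilon_1\le\varepsilon_0$, depending only on $p$. How small it must be is determined in the next proof. Put $\kappa=C_1\varepsilon_1$ and $\Lambda=10/(c_0\varepsilon_1^2)$. We first prove Theorem 3.1 under an additional hypothesis.

**(G)** *For each compact set and all large $n$, every pair $(y,t)$ with $y$ in that set and $\Lambda r_n(y)\le t\le1$ is $\varepsilon_1$-good for $\Sigma_n$.*

This hypothesis is inherited by $(\Sigma_n-y_n)/s_n$ if $y_n$ is bounded and $s_n\le1$.

**Proposition 3.4.** *Let an admissible sequence satisfying (G) converge to $(\mathcal L,S)$. After a rotation, the hypotheses of Proposition 3.2 hold, and every helicoid which forms at a point of $S$ has vertical axis.*

*Proof. Step 1: a limit leaf passes through each singular point.* Suppose that a helicoid with axis $\mathbb Re_z$ forms at $z\in S$. Use coordinates centered at $y_n$, with $e_z$ vertical. For a large fixed $K$, Lemma 2.4 applies with $\varepsilon=\varepsilon_1$, $a=Ks_n$ and $T=1$. The initial graph is the lift of a 10-valued graph in the helicoid. We obtain graphs $u_n$ over $D_{1/4}\setminus D_{Ks_n}$ with gradient at most $\kappa$. We also find that the region
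$$\mathcal C_z=\{x:\ 0<|x-z|<1/2,\ \operatorname{dist}(x,z+\mathbb Re_z)>\kappa|x-z|\}$$
misses $S$, and that $\mathcal L$ has tilt at most $\kappa$ with respect to $e_z$ in it.

A subsequence of the $u_n$ converges to a minimal graph $u$. By (2.1) and analyticity, its separation vanishes. So $u$ is a Lipschitz solution on a punctured disk, and it extends to a smooth minimal graph $\Gamma_z$ through $z$. Apply (2.2) to $u_n$ on $D_b\setminus D_{K's_n}$, and let first $n\to\infty$ and then $K'\to\infty$. This gives $|\nabla u|\le C\operatorname{osc}_{D_b}\nabla u$ on $\partial D_b$. Letting $b\to0$, we find
$$T_z\Gamma_z=e_z^\perp.\tag{3.2}$$
The leaf containing $\Gamma_z\setminus\{z\}$ is a limit leaf, since otherwise (L2) would force the separation of $u_n$ to vanish.

Using Corollary 3.3, fix such $e_z$, $\mathcal C_z$ and $\Gamma_z$ for every $z\in S$. If $z,z'\in S$ and $|z-z'|\le1/20$, then $\Gamma_z$ meets $\mathcal C_{z'}$. So the lines $\mathbb Re_z$ and $\mathbb Re_{z'}$ make an angle of at most $2\kappa$.

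*Step 2: limit leaves lie in planes.* Let $L$ be a limit leaf. Form a smooth surface $\hat L$ by adding to $L$ those $z\in S$ for which $\Gamma_z\setminus\{z\}\subset L$. We show that $\hat L$ is complete.

Fix $z\in S$ and take $e_z$ vertical. Let $x\in L\cap B_{1/40}(z)$, let $z'$ be a nearest point of $S$, and put $d=|x-z'|$. By (M3), $|A|\le C/d$ on $L\cap B_{d/2}(x)$. Follow a geodesic of length $4\kappa d$ from $x$ whose initial direction $v$ satisfies $v\perp e_{z'}$ and $v\cdot(x-z')\ge0$. If $\kappa$ is small, it ends in $\mathcal C_{z'}$, and the normal turns by at most $C\kappa$ along it. Hence $\hat L$ has tilt at most $C\kappa$ throughout $B_{1/40}(z)$.

We claim that every horizontal segment of length at most $1/100$ lifts to $\hat L$ from any point of $\hat L\cap B_{1/100}(z)$ over its initial point. A lift which cannot be continued converges to some $z'\in S$. Center the coordinates at $z'$. The end of the lift lies over a radial segment and satisfies $|x_3|\le C\kappa\rho$. Lifting circles within $\mathcal C_{z'}$, we extend it to a minimal graph over $\{0<\rho<\rho_0,\ |\theta-\theta_0|\le6\}$ with gradient at most $C\kappa\le\eta$.

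Let $v$ be the difference between this graph and $\Gamma_{z'}$. Then $|v|\le C\rho$, and $v$ vanishes everywhere or nowhere. If it vanishes nowhere, Lemma 2.1 with $h=0$ gives $|v|\ge c\rho^{1/2}$ along the segment as $\rho\to0$, a contradiction. So $v=0$, the point $z'$ belongs to $\hat L$, and the lift continues. This proves the claim.

Thus $\hat L$ is complete. The added points are discrete in $\hat L$, so by (M3) and logarithmic cutoffs its two-sided cover is stable. Therefore $\hat L$ is a plane. Two such planes cannot cross, so we may take them all horizontal. They cover $S$ by Step 1, and (3.2) shows that every helicoid which forms has vertical axis.

*Step 3: each plane $P$ contains at most one singular point.* We lift a commutator; compare [1]. The set $P\cap S$ is discrete because $\mathcal C_z\cap S=\emptyset$ for all $z\in S$.

Fix $o\in P\setminus S$. Number consecutively, by height, the finitely many points of $\Sigma_n$ on a short vertical segment centered at $o$. By (L1), a fixed loop $c\subset P\setminus S$ based at $o$ lifts from all points whose distance to $P$ is $o(1)$. Lifting preserves order and is inverted by lifting $c^{-1}$. So on these points it shifts the numbering by a single integer $m_n(c)$. This integer is additive in $c$, and for large $n$ it is unchanged by a given free homotopy. Since the graphs $u_n$ of Step 1 have nonzero separation, along a subsequence
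$$m_n(c)\ne0\quad\text{if $c$ is simple and encloses exactly one point of }S.\tag{3.3}$$

Suppose that $P$ contains two singular points. Choose simple loops $c_1,c_2\subset P\setminus S$ which meet only at $o$ and bound disjoint open disks, each containing exactly one singular point. The commutator $c_1c_2c_1^{-1}c_2^{-1}$ has a closed lift. This lift is a path with four edges, and consecutive edges lie over different loops. So it contains a simple closed curve $\gamma_n$ made of whole edges. By admissibility, $\gamma_n$ bounds a disk of area at most a constant $A_0$.

Take an edge of $\gamma_n$, lying over $c_i$. On the outer side of $c_i$, attach a simply connected domain of area greater than $A_0$ in $P\setminus(S\cup c_1\cup c_2)$. On the inner side, attach a piece of the universal cover of a thin open collar of $c_i$, also of area greater than $A_0$. For large $n$ both lift to $\Sigma_n$, starting from the chosen edge. Both lifts are injective, the second by (3.3). They are connected, disjoint from $\gamma_n$, and adjacent to it on opposite sides. One of them therefore lies in the disk bounded by $\gamma_n$, which is too small to contain it. □

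**Proposition 3.5.** *Theorem 3.1 holds for sequences satisfying (G).*

*Proof.* By Propositions 3.2 and 3.4, we need only consider the case where $S\ne\emptyset$ and all leaves are horizontal. Call $y\in\Sigma_n$ a *core point* if $T_y\Sigma_n$ is vertical and
$$r_n\ge\tfrac12c_0\,r_n(y)\quad\text{on }B_{2r_n(y)}(y).$$
Suppose that rescalings of the $\Sigma_n$ converge to a vertical helicoid. Then each point of its axis is a limit of rescaled core points. This follows from (L3), since the vertical component of the normal changes sign across the axis. In particular, each $z\in S$ is a subsequential limit of core points.

Conversely, let $y_n$ be a bounded sequence of core points, along any subsequence, and put $s_n=r_n(y_n)$. Since the leaves are horizontal, $s_n\to0$. The sequence $(\Sigma_n-y_n)/s_n$ satisfies (G). Any limit of it has $r_\infty(0)=1$ and no singular point in $B_2$, so it is not flat by (L3). By Propositions 3.2 and 3.4 it is a vertical helicoid. Its tangent plane at $0$ is vertical, so its axis is the $x_3$-axis.

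These two observations imply the following. Given a ball and $\tau>0$, for large $n$ every core point $y$ in the ball has $r_n(y)\le\tau$, and there are core points $y^\pm$ with
$$|y^\pm-y\mp r_n(y)e_3|\le\tau\,r_n(y).$$
Start near $z\in S$ and iterate in both directions. For fixed $n$ the steps are bounded below, so both chains leave the ball. Letting $\tau\to0$ and the ball grow, we see that every point of the vertical line through $z$ is a limit of core points. This line therefore lies in $S$. By Proposition 3.4, every horizontal plane is now the closure of a leaf and contains exactly one singular point. This is case (3).

For the last assertion of the theorem, the chains provide core points $y_n\to0$ whose heights differ from those of $x_n$ by at most $2s_n$, where $s_n=r_n(y_n)$. Center the coordinates at $y_n$. As in Step 1 of Proposition 3.4, for a large fixed $K$ and along a subsequence, $\Sigma_n$ has tilt at most $\kappa$ on
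$$\{2Ks_n\le\rho\le1/4,\ |x_3|\le\rho\}.$$
If $\rho(x_n)<2Ks_n$, lift a ruling of the limiting helicoid to join $x_n$, by a path of length $O(s_n)$, to a point with $\rho\ge2Ks_n$ and $|x_3|\le3s_n$. In either case, the outward radial segment then lifts within the region above as far as $\rho=1/4$.

These lifts have length at most $1/3$. Since the leaves are horizontal, they subconverge to a segment in $\{x_3=0\}$. Continue to $\rho=1$ by (L1), and lift $\{1\le\rho\le M,\ |\theta|\le N\pi\}$, now in the original coordinates. The separation is nonzero by (3.3). □

*Proof of Theorem 3.1.* We show that (G) always holds. For $\Sigma$ admissible in $B_R$, call $(y,t)$ *bad* if $y\in B_R$, $t\ge\Lambda r(y)$, and $(y,t)$ is not $\varepsilon_1$-good. Let $\delta(\Sigma)$ be the infimum of $t/(R-|y|)$ over bad pairs. It is positive, by the lower bound for $r$ in Section 1. It suffices to bound it below by a positive constant depending only on $p$.

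Suppose that $\delta(\Sigma_n)\to0$. Choose bad pairs whose ratios are at most $\frac32\delta(\Sigma_n)$, and translate and rescale so that each becomes $(0,2)$. The new surfaces are admissible in balls $B_{R_n}$, where $2/R_n$ is the ratio of the chosen pair, so $R_n\to\infty$. A pair with $|y|\le R_n/10$ and $t\le1$ has ratio at most
$$\frac{10}{9R_n}<\frac{4}{3R_n}\le\delta(\Sigma_n),$$
so it is not bad. Thus the new sequence satisfies (G), and Proposition 3.5 applies to a convergent subsequence.

We have $r_\infty(0)\le2/\Lambda$, so (L3) excludes case (1). In case (2), the pitch and the distance from $0$ to the axis are at most $\varepsilon_1^2/5$. In case (3), $\operatorname{dist}(0,S)\le\varepsilon_1^2/5$. Let $e$ be the direction of the axis or of $S$. The compact set
$$\overline B_2\cap\{\operatorname{dist}(\cdot,\mathbb Re)\ge2\varepsilon_1\}$$
misses $S$, and on it $\mathcal L$ has tilt at most $\varepsilon_1/5$ with respect to $e$. Hence $(0,2)$ is $\varepsilon_1$-good for large $n$, a contradiction. □

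## 4. An Isoperimetric Property

The next lemma takes the place of the weak convex hull property of [23]. It is the source of the constant $(4\pi)^{1/p}$.

**Lemma 4.1.** *Let $E_n\subset\overline B_1$ be compact surfaces with nonempty piecewise smooth boundaries of lengths $\ell_n\to0$. Suppose that $\|H\|_{L^p(E_n)}\le\lambda<(4\pi)^{1/p}$. Then for large $n$, every point of $E_n$ is within distance $C(p,\lambda)\ell_n$ of $\partial E_n$. If the boundaries are connected, then $\operatorname{Area}(E_n)\le\ell_n^2$ for large $n$.*

*Proof.* Write $|E_n|$ for the area. The first variation formula for the position vector gives
$$|E_n|\le\int_{E_n}|H|+\ell_n/2\le\lambda|E_n|^{1-1/p}+\ell_n/2 .$$
If $p=\infty$, then $|E_n|\to0$, and so $\int H^2\to0$. If $p<\infty$, then $\limsup|E_n|\le\lambda^p$, and Hölder's inequality gives $\limsup\int H^2\le\lambda^p<4\pi$.

As in Simon's monotonicity formula [21], let $y$ be an interior point and take $X=(x-y)/|x-y|^2$. Its tangential divergence is $2|X^\perp|^2$, so the first variation formula gives
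$$2\pi\le\int_{E_n}\big(2|H||X^\perp|-2|X^\perp|^2\big)+\int_{\partial E_n}|X|\le\frac12\int_{E_n}H^2+\frac{\ell_n}{\operatorname{dist}(y,\partial E_n)} .$$
This proves the first assertion.

If $\partial E_n$ is connected, then $E_n\subset B_{C\ell_n}(y_n)$ for some $y_n\in\partial E_n$. The field $x-y_n$ gives
$$|E_n|\le C\ell_n|E_n|^{1/2}\|H\|_{L^2}+\ell_n^2/4.$$
Hence $|E_n|\le C\ell_n^2$. Since $p>2$, it follows that $\|H\|_{L^2}\to0$, and the same inequality yields $|E_n|\le(1/4+o(1))\ell_n^2$. □

Applying the lemma to the subdisks bounded by short curves, we obtain the following.

**Corollary 4.2.** *There is $c=c(p,\lambda)>0$ such that a disk as in Theorem 0.1 is admissible in $B_{c(R-|x|)}(x)$ for every $x\in B_R$.*

## 5. Structure Theorem

By Corollary 4.2, Theorem 0.1 is a special case of the next result.

**Theorem 5.1.** *Given $2<p\le\infty$, $N$ and $\varepsilon>0$, there is $C$ with the following property. If $\Sigma$ is admissible in $B_d$, $0\in\Sigma$, and $r(0)\le r_0<d/C^2$, then after a rotation conclusions (1) and (2) of Theorem 0.1 hold.*

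*Proof.* We may assume $N\ge10$. Put $\varepsilon'=\min(\varepsilon_0,\varepsilon/C_1)$. We claim that there is $K$ such that, whenever a surface through $0$ is admissible in $B_K$ and has $r(0)\le1/K$:

- the pair $(0,1)$ is $\varepsilon'$-good;
- after a rotation, the surface contains an $N$-valued graph $u$ over $D_M\setminus D_1$ with $|u|,|\nabla u|\le\varepsilon'$, at intrinsic distance at most 2 from $0$.

Indeed, counterexamples with $K\to\infty$ would form an admissible sequence with $0\in S$. A subsequence would fall under case (3) of Theorem 3.1, which gives both properties along a further subsequence.

Increase $K$ so that $K^{-\beta}\le\varepsilon'$. Put $C=4MK$, $a=Cr_0/2$ and $T=d/K$. For each $t\in[a,T]$, the claim applies to $\Sigma/t$. So all the hypotheses of Lemma 2.4 hold with $\varepsilon'$, and the initial graph is at intrinsic distance at most $2a$ from $0$. The lemma gives (2). It also gives a graph whose part over $D_{d/C}\setminus D_{2a}$ is at intrinsic distance at most $4a=2Cr_0$ from $0$. This is (1). □

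**Remark 5.2.** Theorem 0.1 of [23] concerns disks in $B_l$ with $\sup|A|\le2|A|(0)=2k$, with $\nabla H$ bounded in $L^{q'}$ for some $q'>2$, and with $\|H\|_{L^{p'}}$ small for some $p'\ge1$. Since $|H|\le2k$, the norm $\|H\|_{L^p}$ is small for $p=\max(p',3)$.

Moreover $r(0)\le C'/k$, for an absolute constant $C'$, once $\|H\|_{L^{p'}}$ is small enough. Otherwise, the Hölder bound on $H$ and Schauder estimates would give $C^2$ convergence to a minimal graph over $D_{C'/(3k)}$ with gradient at most 1 and $|A|(0)=k$. This is impossible for large $C'$. So for $k$ and $l$ large, depending on $N$ and $p'$, the theorem of [23] follows from Theorem 0.1.

Next we prove the one-sided estimate. By the example in [23, Section 5], it cannot take the form of a pointwise bound on $|A|$.

**Corollary 5.3.** *Let $2<p\le\infty$ and $\lambda<(4\pi)^{1/p}$. There is $c>0$ with the following property. If $\Sigma\subset\overline B_R\cap\{x_3>0\}$ is an embedded disk with $\partial\Sigma\subset\partial B_R$ and $R^{1-2/p}\|H\|_{L^p}\le\lambda$, then $r(0)\ge cR$. In particular, each point of $\Sigma\cap B_{cR/2}$ is the center of a graph over a disk of radius $cR/3$ which satisfies (1.1).*

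*Proof.* Take $R=1$ and suppose that $r_n(0)\to0$ for a sequence of such disks. By Corollary 4.2, their dilations by $r_n(0)^{-1/2}$ form an admissible sequence with $0\in S$. By Theorem 3.1 a subsequence accumulates at every point of $\mathbb R^3$. But the disks lie in a half-space. □

The last corollary needs no smallness when $p<\infty$. For minimal disks, the assertion about $C^1$ curves is due to White [24], building on [5, 12]. Even for minimal disks, $S$ can be any closed subset of a segment [11].

**Corollary 5.4.** *Let $\Sigma_n\subset\overline B_1$ be embedded disks with $\partial\Sigma_n\subset\partial B_1$ and $\|H_n\|_{L^p}\le\lambda$, where $2<p<\infty$ and $\lambda<\infty$. After passing to a subsequence, there are a set $F\subset B_1$ of at most $\lambda^p/(4\pi)$ points and a relatively closed set $S\subset B_1\setminus F$ such that:*

1. *Near each point of $B_1\setminus(S\cup F)$, the $\Sigma_n$ are unions of graphs with uniform $C^{1,\alpha}$ bounds.*
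2. *A helicoid forms at each point of $S$, and $S$ is locally contained in a $C^1$ curve.*
3. *Limits of tangent planes of the $\Sigma_n$, taken at points which approach $z\in S$ nontangentially to this curve, converge to the normal plane of the curve at $z$.*

*The same holds with $F=\emptyset$ if $p=\infty$ and $\lambda<1$.*

*Proof.* Call a simple closed curve of length $\ell$ in $\Sigma_n$ a *neck* if the disk it bounds has area greater than $\ell^2$. Suppose that $p<\infty$ and that, along a subsequence, necks shrink to $k$ distinct points of $B_1$. The disks they bound are nested or disjoint. Remove from each disk the others that it contains. This gives $k$ connected surfaces $E_n^i$ with disjoint interiors.

Suppose that $\liminf\int_{E^i_n}|H|^p<4\pi$. By Lemma 4.1, along a subsequence $E_n^i$ lies within $o(1)$ of its boundary. Being connected, it then has only one boundary curve, and the lemma contradicts the definition of a neck. Hence $4\pi k\le\lambda^p$.

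Choose the subsequence so that $k$ is maximal, and let $F$ consist of the $k$ points. By maximality, each point of $B_1\setminus F$ is the center of a ball in which $\Sigma_n$ is admissible for all large $n$. For $p=\infty$ this holds with $F=\emptyset$, by Corollary 4.2.

Pass to a further subsequence so that the functions $r_n$ converge on $B_1$, and the sets of pairs $(x,T_x\Sigma_n)$ converge to a closed set $\mathcal T$. Let $S$ be the zero set of $\lim r_n$ in $B_1\setminus F$. Then (1) follows from (1.1), and helicoids form by Corollary 3.3.

Fix $z_0\in S$. For $z\in S$ near $z_0$, apply Theorem 5.1 at points of $\Sigma_n$ tending to $z$. For each small $\varepsilon$ we obtain a radius $t_\varepsilon$, independent of $z$, and a line $l(z,\varepsilon)$ through $z$. The region
$$\{x:\ 0<|x-z|<t_\varepsilon,\ \operatorname{dist}(x,l(z,\varepsilon))>\varepsilon|x-z|\}$$
misses $S$, and in it the planes of $\mathcal T$ have tilt at most $\varepsilon$ with respect to the line. The region also contains limits of the multi-valued graphs, which surround the line at every radius less than $t_\varepsilon/2$.

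Compare tilts at a point of these graphs lying in two such regions. We find that $l(z,\varepsilon)$ and $l(z,\varepsilon')$ make an angle of at most $\varepsilon+\varepsilon'$. Likewise $l(z,\varepsilon)$ and $l(z',\varepsilon)$ make an angle of at most $2\varepsilon$ when $|z-z'|\le t_\varepsilon/10$. So $l(z,\varepsilon)$ converges uniformly, as $\varepsilon\to0$, to a continuous line field $l(z)$ on $S$ near $z_0$.

Chords of $S$ from $z$ which are shorter than $t_\varepsilon$ make an angle of at most $3\varepsilon$ with $l(z)$. Near $z_0$, therefore, $S$ is a graph over a closed subset of $l(z_0)$ satisfying the hypotheses of Whitney's $C^1$ extension theorem. This gives a $C^1$ curve containing $S$ and tangent to $l(z)$ at each $z\in S$, and proves (2) and (3). □

## 6. Examples Showing that the Bounds on $p$ and $\lambda$ Are Sharp

**1. The exponent.** Let $f:\mathbb R\to[0,1/5]$ be smooth, with $f=0$ on $(-\infty,1]$ and $f=1/5$ on $[2,\infty)$. For small $s>0$, let $\Sigma_s\subset\overline B_1$ be the graph over $\overline D_1$ of
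$$u_s=x_1\,f\Big(\frac{\log\rho}{\log s}\Big).$$
Then $u_s=0$ for $\rho\ge s$ and $u_s=x_1/5$ for $\rho\le s^2$, so $r(0)\le2s$. In between, $|\nabla^2u_s|\le C/(\rho|\log s|)$. Hence $\int H^2\le C/|\log s|$, and $\|H\|_{L^p}\to0$ for every $1\le p\le2$.

For small $s$ we have $|\nabla u_s|\le1/4$. Suppose that $\Sigma_s$ contained a 2-valued graph with gradient at most $1/4$ over some plane. The normal of that plane would be within $2\arctan(1/4)$ of the vertical. But a line in such a direction meets $\Sigma_s$ at most once. So Theorem 0.1 fails for $p\le2$, however small $\lambda>0$ is.

**2. The constant.** Let $2<p\le\infty$ and $\lambda>(4\pi)^{1/p}$. Consider the boundary of the $(1-2\sigma)$-neighborhood of the horizontal disk $\overline D_\sigma$. Its principal curvatures lie in $[0,(1-2\sigma)^{-1}]$, and its area tends to $4\pi$ as $\sigma\to0$. Fix $\sigma$ small and smooth the profile curve. We obtain a sphere of revolution in $B_1$ with $\|H\|_{L^p}<\lambda$, whose top contains a flat disk of radius $\sigma/2$ at height $h=1-2\sigma$.

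For small $s$, put $h_s=s\operatorname{arccosh}(\sigma/s)$. Join this sphere to the horizontal section of $\overline B_1$ at height $h+2h_s$ by the catenoid
$$x_3=h+h_s\pm s\operatorname{arccosh}(\rho/s),\qquad s\le\rho\le\sigma/4,$$
interpolating on $\sigma/4\le\rho\le\sigma/2$. The interpolation has mean curvature $O(s)$. So for small $s$ the result is an embedded disk with boundary in $\partial B_1$ and $\|H\|_{L^p}\le\lambda$.

At a point $x$ of the waist we have $r(x)\le s$, while $1-|x|\ge\sigma$. The conclusion of Theorem 0.1 with $N=5$ and $r_0=s$ would give five collinear points of the disk within $O(s)$ of $x$, and hence on the catenoid. But a line meets a catenoid at most four times. This is clear for horizontal lines. For other lines it holds because $\cosh^2t$ minus a quadratic polynomial has positive fourth derivative. So Theorem 0.1 fails for every $\lambda>(4\pi)^{1/p}$. The same example shows that the set $F$ in Corollary 5.4 cannot be omitted.
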